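# Higher-order Cheeger inequalities in abstract measure spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Franceschi, Pinamonti, Saracco and Stefani bounded the Cheeger constant of an abstract perimeter-measure space by its first $p$-eigenvalue. We extend this to every order $k$, with the same index on both sides. Assuming only a chain rule, we find $k$ disjointly supported functions whose Rayleigh quotients are within a power of $\log k$ of the $k$-th max–min value of the $p$-energy. We determine the optimal power for every $1\le p<\infty$. For $p=2$ on graphs and manifolds, this gives the optimal factor $\log k$ in Miclo's spectral partition problem and strengthens Li's recent sharp higher-order Cheeger inequality. For $p=1$ it proves a conjecture of Zhang, with $\log k$ in place of the conjectured $k^2$. For an arbitrary symmetric, submodular, lower semicontinuous perimeter, the optimal factor has order $k$.

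## 1. Introduction

Let $(X,\mathscr A,m)$ be a $\sigma$-finite measure space with a perimeter $P:\mathscr A\to[0,\infty]$. Put
$$H_k(\Omega)=\inf\ \max_{i\le k}\frac{P(E_i)}{m(E_i)},$$
where the infimum is over disjoint $E_1,\dots,E_k\subset\Omega$ of finite positive measure. The $k$-Cheeger constant $h_k$ of [FPSS] has a sum in place of the maximum, so $H_k\le h_k\le kH_k$. The main spectral results of [FPSS] (Theorem 5.4 and Corollary 6.4) are
$$h_1(\Omega)=\lambda_{1,1}(\Omega),\qquad h_1(\Omega)\le p\,\lambda_{1,p}(\Omega)^{1/p}.\tag{1}$$

We extend (1) to higher eigenvalues. For an even energy $\mathcal F:L^p(m)\to[0,\infty]$, the $k$-th variational eigenvalue is
$$\lambda_{k,p}=\inf_{\mathcal K}\sup_{\mathcal K}\mathcal F .$$
Here $\mathcal K$ ranges over compact symmetric subsets of the unit sphere of $L^p(m)$ of Krasnoselskii genus at least $k$. This means that every odd continuous map $\mathcal K\to\mathbb R^{k-1}$ has a zero.

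### Previous results

**Graphs, $p=2$.** Lee, Oveis Gharan and Trevisan [LOT] proved $H_k\le Ck^2\sqrt{\lambda_{k,2}}$. A factor $\sqrt{\log k}$ suffices if the eigenvalue index is multiplied by a constant [LOT, LRTV]. With equal indices, Lau obtained $(\log k)^{3/2}$ (see [Li, §1]). In 2026, Li [Li] proved the optimal bound
$$H_k\le C\sqrt{\lambda_{k,2}\log(k+1)}.$$

**Disjoint functions.** Miclo [Mi] asked for more: $k$ disjointly supported functions with Rayleigh quotients at most $C(k)\lambda_{k,2}$. This was proved in [LOT] with $C(k)=O(k^6)$. Li reports [Li, §1] that an earlier method, with a weaker polylogarithmic bound, also produces disjoint functions. The sharp theorem of [Li] concerns sets only.

**General $p$.** The inequalities of [TH, LM] replace the index of $H_k$ by a nodal count. By comparison with $p=2$, Zhang [Zh, Theorem 1.4] proved on graphs that
$$\lambda_{k,p}\ge \frac{H_k^p}{C_pk^{2p}}\quad(p\ge2),\qquad \lambda_{k,p}\ge \frac{H_k^2}{Ck^4}\quad(p\le2).$$
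This comparison carries Li's bound to graphs with $p\ge2$, but gives the wrong power of $H_k$ when $p<2$. Zhang conjectured that the $k$-th min–max eigenvalue of the graph $1$-Laplacian is at least $H_k/(Ck^2)$. For convex Euclidean domains, dimension-dependent bounds appear in [Liu]. Partition problems and their limits as $p\to1$ are studied in [BP, SS].

### New results

Fix $1\le p<\infty$. A *gradient structure* $\mathcal S$ consists of:

- two $\sigma$-finite measures $m,\mu$ on a measurable space $Z$, possibly mutually singular;
- a vector space $\mathcal A$ of bounded, everywhere defined, measurable functions that are $p$-integrable for $m$;
- a map $u\mapsto|Du|$ from $\mathcal A$ to the nonnegative elements of $L^p(\mu)$.

We require two axioms. Inequalities between gradients hold $\mu$-a.e.

**(G1)** $|D(au+bv)|\le|a||Du|+|b||Dv|$ for $a,b\in\mathbb R$.

**(G2)** If $\Phi\in C^1(\mathbb R)$ and $\Phi(0)=0$, then $\Phi(u)\in\mathcal A$ and $|D\Phi(u)|\le|\Phi'(u)||Du|$.

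The structure is *Hilbertian* if $|D(u+v)|^2+|D(u-v)|^2=2|Du|^2+2|Dv|^2$ for all $u,v$. No topology, compactness or completeness is assumed.

Write $\|u\|=\|u\|_{L^p(m)}$, $\mathcal E(u)=\int|Du|^pd\mu$ and $R(u)=\mathcal E(u)^{1/p}/\|u\|$, with $R(u)=\infty$ if $\|u\|=0$. Functions are *disjoint* if their pairwise products vanish everywhere. Define
$$L_k=\inf_{u_1,\dots,u_k\in\mathcal A\text{ disjoint}}\ \max_iR(u_i),\qquad \nu_k=\sup_V\inf_{u\in V\cap\mathcal A}R(u),$$
where $V$ ranges over closed subspaces of $L^p(m)$ of codimension less than $k$. Thus $\nu_k^p$ is Courant's max–min value. The eigenvalues $\lambda_{k,p}$ of $\mathcal S$ are those of the lower semicontinuous envelope $\overline{\mathcal E}$ of $\mathcal E$ on $L^p(m)$.

**Theorem 1.** Let $\alpha=1$ for general gradient structures, and $\alpha=\max\{1/p,1/2\}$ for Hilbertian ones. There is $C_p$, depending only on $p$, such that for all $k\ge1$,
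$$\nu_k\le\lambda_{k,p}^{1/p}\le L_k\le C_p(\log 2k)^\alpha\,\nu_k .$$
For every $p$, and in both classes, the order $(\log 2k)^\alpha$ is optimal.

**Corollary 2.** Let $p>1$, and let the relative perimeter $\mathsf P$ satisfy the hypotheses (RP.1)–(RP.4), (RP.+), (RP.L) of [FPSS, Theorem 6.3]. Assume that $\mathsf P(E;\cdot)=\mathsf P(F;\cdot)$ whenever $\chi_E+\chi_F=1$ a.e. Let $\Omega$ be open, with $m(\Omega)<\infty$ and $m(\partial\Omega)=0$. Then the eigenvalues of the $p$-energy on $\mathsf W^{1,p}_0(\Omega,m)$ satisfy
$$\frac{h_k(\Omega)}k\le H_k(\Omega)\le C_p\log(2k)\,\lambda_{k,p}(\Omega)^{1/p}.$$

The symmetry assumption is the relative form of (P.7) in [FPSS], and it makes the energy even. We assume $m(\partial\Omega)=0$ because [FPSS] allows test functions supported in $\overline\Omega$.

**Corollary 3.** Let $\mathcal F$ be one of the following energies, extended by $+\infty$ to $L^p(m)$.

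(a) $\int|\nabla u|^pdm$ on $W_0^{1,p}(\Omega)$, where $\Omega$ is open in a weighted Riemannian manifold of any dimension.

(b) $\iint|u(x)-u(y)|^pdJ$ on functions vanishing outside $\Omega\subset X$, where $J$ is a $\sigma$-finite measure on $X\times X$ with marginals absolutely continuous with respect to $m$.

Then
$$\inf_{u_1,\dots,u_k\text{ disjoint}}\max_i\frac{\mathcal F(u_i)}{\|u_i\|^p}\le C_p(\log2k)^{\max\{1,p/2\}}\lambda_{k,p}.\tag{2}$$
In case (a), and for finite weighted graphs with the degree measure,
$$H_k\le C_p(\log 2k)^{\max\{1/p,1/2\}}\lambda_{k,p}^{1/p}.\tag{3}$$

For $p=2$, (2) solves Miclo's problem with $C(k)=O(\log k)$ and implies Li's theorem. For $p=1$, (3) gives $\lambda_{k,1}\ge H_k/(C\log2k)$. This proves Zhang's conjecture, since the Yang-index eigenvalues used there dominate $\lambda_{k,1}$.

For $p\ge2$, the orders in (2) and (3) are optimal. For $p<2$, and for non-Hilbertian structures, our optimality statement concerns $\nu_k$. With $\lambda_{k,p}^{1/p}$ in its place, we only show that the best exponent lies in $[1/2,\alpha]$.

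Finally, we treat perimeters with no gradient structure. As in [FPSS], let $\operatorname{Var}(u)=\int_{\mathbb R}P(\{u>t\})\,dt$. Let $\lambda_{k,1}(\Omega)$ be its eigenvalues on the $L^1$ functions vanishing outside $\Omega$.

**Theorem 4.** Suppose that $P(\emptyset)=0$, that $P(E)=P(X\setminus E)$, that $P(E\cap F)+P(E\cup F)\le P(E)+P(F)$, and that $P$ is $L^1$-lower semicontinuous. If $m(\Omega)<\infty$, then
$$\lambda_{k,1}(\Omega)\le H_k(\Omega)\le36k\,\lambda_{k,1}(\Omega).$$
The factor $36k$ cannot be replaced by anything smaller than $k/2$.

**Method.** Section 3 proves Theorem 1 with a polynomial loss in the index. Section 4 decomposes a structure into pieces, with constants independent of $k$. Section 5 uses this to reduce order $k$ to a small power of $k$, and concludes by induction.

Section 3 builds on random localization [LOT] and on the tensoring idea behind orthogonal separators [CMM]. Section 4 uses Maz'ya's truncation method [Ma]. Its pieces are functional analogues of expander decompositions [OT] and of the cores and stable sets of Lau and Li [Li].

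## 2. Preliminaries

Throughout, $C$ depends only on $p$, and $\ell(k)=\log_2(2k)$. Both $L_k$ and $\nu_k$ are nondecreasing in $k$. Multiplying $\mu$ by $t^p$ multiplies both by $t$; we call this *scaling*.

Put $\mathcal A^+=\mathcal A+\mathbb R$ and $|D(u+c)|=|Du|$. This is consistent: if $1\in\mathcal A$, then (G2) with $\Phi(1)=1$, $\Phi'(1)=0$ gives $|D1|=0$. The axioms hold on $\mathcal A^+$ without the restriction $\Phi(0)=0$.

Call a function on $\mathbb R^d$ *elementary* if it is built from the coordinates by finitely many linear combinations and compositions with functions in $C^1(\mathbb R)$. By polarization, products of elementary functions are elementary.

**Lemma 5.** Let $v\in\mathcal A^d$. There are seminorms $|\cdot|_z$ on $\mathbb R^d$, measurable in $z$, with $|D(\xi\cdot v)|(z)=|\xi|_z$ a.e. for each $\xi$. In the Hilbertian case they are Hilbert seminorms. If $\Phi$ is elementary, then $\Phi(v)-\Phi(0)\in\mathcal A$ and
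$$|D\Phi(v)|(z)\le|\nabla\Phi(v(z))|_z .$$

*Proof.* Outside one null set, $\xi\mapsto|D(\xi\cdot v)|(z)$ is a seminorm on $\mathbb Q^d$. It obeys the parallelogram law in the Hilbertian case. By (G1), its continuous extension represents $|D(\xi\cdot v)|$ for real $\xi$ too. The membership claim follows from (G2).

We show by induction on the construction of $\Phi$ that
$$|D(\Phi(v)-\xi\cdot v)|\le|\nabla\Phi(v)-\xi|_z\quad\text{for every }\xi.$$
This holds for coordinates and is preserved by scalar multiplication. Suppose it holds for $\Phi$ and $\Psi$, and let $\psi\in C^1(\mathbb R)$. For $\eta\in\mathbb Q^d$ and $c\in\mathbb Q$, the axioms give
$$|D(\Phi(v)+\Psi(v)-\xi\cdot v)|\le|\nabla\Phi-\eta|_z+|\nabla\Psi+\eta-\xi|_z,$$
$$|D(\psi(\Phi(v))-\xi\cdot v)|\le|\psi'(\Phi)-c|\,|\nabla\Phi|_z+|c\nabla\Phi-\xi|_z .$$
At each point, let $\eta\to\nabla\Phi$ and $c\to\psi'(\Phi)$. ∎

In particular, $\mathcal A\cdot\mathcal A^+\subset\mathcal A$ and $|D(fg)|\le|f||Dg|+|g||Df|$.

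A *ramp* is a function $\sigma\in C^1(\mathbb R)$ with $0\le\sigma'\le1$ that vanishes on $(-\infty,\varepsilon]$ for some $\varepsilon>0$. Ramps approximate $t_+$ from below.

For $\gamma\in(1,2]$, fix a nondecreasing $\zeta_\gamma\in C^1(\mathbb R)$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[\gamma,\infty)$. Write $\zeta=\zeta_2$, chosen with $\zeta'\le2$. Note that $\zeta(t)\le t$ for $t\ge0$. For $f\in\mathcal A^+$ put
$$f_t=\zeta_\gamma(|f|/t),\qquad\Gamma_t=t^{-1}\zeta_\gamma'(|f|/t)|Df|\ \ge|Df_t|.$$
Let $\rho$ be the finite measure $pt^{p-1}dt$ on $(0,\sup|f|)$. Pointwise on $Z$,
$$\int 1_{\{f_t>0\}}d\rho\le|f|^p,\qquad\int1_{\{f_t=1\}}d\rho\ge\gamma^{-p}|f|^p,\qquad\int\Gamma_t^p\,d\rho\le c_\gamma|Df|^p,\tag{4}$$
where $c_\gamma=p\int_1^\gamma\zeta_\gamma'(s)^p\,ds/s$.

**Lemma 6.** We have $\nu_k\le\lambda_{k,p}^{1/p}\le L_k$. If $1\in\mathcal A$, then $L_2\le4\nu_2$.

*Proof.* Let $V$ be the kernel of a continuous linear map $\Pi:L^p(m)\to\mathbb R^{k-1}$. A set of genus at least $k$ contains some $u\in V$. If $\overline{\mathcal E}(u)<\infty$, take $u_j\in\mathcal A$ with $u_j\to u$ and $\mathcal E(u_j)\to\overline{\mathcal E}(u)$. Let $\iota:\Pi(\mathcal A)\to\mathcal A$ be a linear right inverse of $\Pi$. Then $\iota\Pi u_j\to0$ in norm and in energy, and $u_j-\iota\Pi u_j\in V\cap\mathcal A$. This proves the first inequality.

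If $u_1,\dots,u_k$ are disjoint and $\sigma$ is a ramp, the functions $\sigma(|u_i|)$ are disjoint and have disjointly supported gradients. So $R\le\max_iR(\sigma(|u_i|))$ on the nonzero elements of their span. Letting $\sigma(t)\to t_+$ and using the Borsuk–Ulam theorem gives the second inequality.

Finally, suppose $1\in\mathcal A$, so that $m$ is finite. Let $f\in\mathcal A$ have mean zero and $\|f\|>0$. Choose $c$ with $\|(f-c)_+\|=\|(f-c)_-\|$. Since $\|f\|\le2\|f-c\|$, both norms are at least $\|f\|/4$. The disjoint functions $\sigma(\pm(f-c))$ give $L_2\le4R(f)$ in the limit. ∎

## 3. A bound with polynomial loss in the index

**Proposition 7.** There are a constant $C_0$ and a positive integer $B$, depending only on $p$, such that $L_n\le C_0\ell(n)^\alpha\nu_{Bn^6}$ for all $n$.

*Proof.* By scaling, it suffices to assume $L_n>L:=C_0\ell(n)^\alpha$ and prove $\nu_{Bn^6}\ge1$. Put
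$$\mathcal U=\{u\in\mathcal A:\|u\|=1,\ \mathcal E(u)\le1\},$$
which we may assume is nonempty, and
$$\kappa=\frac{100^{-p}}3,\qquad s=\frac{\kappa^2}{512n},\qquad l=\lceil8\kappa^{-2}\log(1/s)\rceil\le C\ell(n).$$

A *block projection* is an operator
$$Tu=\sum_be_b\int_{\{e_b>0\}}u\,e_b^{p-1}dm,$$
where the $e_b$ are at most $1/s$ disjoint nonnegative unit vectors of $L^p(m)$. By Hölder's inequality, it is a contractive projection onto their span.

Fix $u_1,\dots,u_r\in\mathcal U$ and a probability vector $(t_i)$. Steps 1–3 produce a block projection with
$$\sum_it_i\|u_i-Tu_i\|\le 6/100.\tag{5}$$

**Step 1: tensor powers.** Choose a ramp $\sigma$ with $\|u_i-\sigma(u_i)+\sigma(-u_i)\|\le1/100$ for all $i$. Let $v_1,\dots,v_d$ be the $d=2r$ functions $t_i^{1/p}\sigma(\pm u_i)$. Put
$$F=\Big(\sum v_j^p\Big)^{1/p},\qquad G=\Big(\sum|Dv_j|^p\Big)^{1/p},\qquad\pi=F^pm.$$
Then $\pi(Z)\le1$ and $\int G^pd\mu\le1$. On $\{F>0\}$ define the probability vectors
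$$q_j=v_j^p/F^p,\qquad q_\omega=q_{\omega_1}\cdots q_{\omega_l}\quad(\omega\in\{1,\dots,d\}^l).$$

Fix $z$ with $F(z)>0$, outside a $\mu$-null set. Gradients below are taken in the variables $v$, modulo the null space of $|\cdot|_z$. By (G2), $|Dv_j|=0$ a.e. on $\{v_j=0\}$, so we may omit the indices with $v_j(z)=0$.

Hölder's inequality gives $|\nabla F|_z\le G$. From $\nabla\log q_j=p(\nabla v_j/v_j-\nabla F/F)$ and $\sum q_j=1$ we get
$$\sum_jq_j|\nabla\log q_j|_z^p\le(2pG/F)^p,\qquad\sum_jq_j\nabla\log q_j=0.$$
Under the law $(q_\omega)$, the vector $\nabla\log q_\omega$ is therefore a sum of $l$ independent, identically distributed, centred vectors $\xi_i$. Hence
$$\sum_\omega q_\omega|\nabla\log q_\omega|_z^p\le C\,l^{\alpha p}(G/F)^p.\tag{6}$$
For $\alpha=1$ this is the triangle inequality. In the Hilbertian case it follows from the Marcinkiewicz–Zygmund inequality in Hilbert space:
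$$\mathbb E\Big|\sum\xi_i\Big|^p\le C\,\mathbb E\Big(\sum|\xi_i|^2\Big)^{p/2}\le C\,l^{\max\{1,p/2\}}\,\mathbb E|\xi_1|^p.$$

**Step 2: random disjoint functions.** Let $\tau_\omega$ be independent and uniform on $(0,2)$. For another ramp $\tilde\sigma$, put
$$\chi_\omega=\zeta(q_\omega/\tau_\omega),\qquad\psi_\omega=\zeta\Big(2\chi_\omega-2\sum_{\omega'\ne\omega}\chi_{\omega'}\Big),\qquad g_\omega=\tilde\sigma(F)\psi_\omega ,$$
with $g_\omega=0$ on $\{F=0\}$. Each $g_\omega$ is an elementary function of $v$ vanishing at the origin. To see this, read $v_j^p$ as a signed power, and modify $1/F^p$ in the region where $\tilde\sigma(F)=0$. Thus $g_\omega\in\mathcal A$. At each point, the argument of $\zeta$ in $\psi_\omega$ exceeds $1$ for at most one $\omega$. So the $g_\omega$ are disjoint.

Let $I_\omega=1_{\{\tau_\omega<q_\omega\}}$ and $I=\sum I_\omega$. Since $|\nabla\chi_\omega|_z\le4I_\omega|\nabla\log q_\omega|_z$, we have
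$$\sum_\omega|\nabla g_\omega|_z^p\le\Big(G+16F\sum_\omega I_\omega|\nabla\log q_\omega|_z\Big)^p\le CG^p+CF^pI^{p-1}\sum_\omega I_\omega|\nabla\log q_\omega|_z^p .$$
By independence, $\mathbb E\,2^I\le e^{1/2}$ and
$$\mathbb E[I_\omega I^{p-1}]\le q_\omega\mathbb E(1+I)^{p-1}\le Cq_\omega.$$
Put $\beta_\omega=\int|\nabla g_\omega|_z^pd\mu\ge\mathcal E(g_\omega)$. Then (6) gives
$$\mathbb E\sum_\omega\beta_\omega\le C\,l^{\alpha p}.\tag{7}$$

**Step 3: concentration on few clusters.** On $\{F>0\}$ use the pseudometric $\Delta(x,y)=\sum_j|q_j(x)-q_j(y)|$. Let $Y$ be the set of points whose closed $\kappa$-ball has $\pi$-measure at most $s$. We claim that $\pi(Y)\le\kappa$.

Put $a_\omega=\int_Yg_\omega^pdm$. We have $\psi_\omega(x)=1$ if $\tau_\omega\le q_\omega(x)/2$ and all the other $I_{\omega'}(x)$ vanish. This event has probability at least $q_\omega(x)/8$. So
$$\mathbb E\sum a_\omega\ge\frac18\int_Y\tilde\sigma(F)^pdm.$$

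By Cauchy–Schwarz, $\big(\sum_j\sqrt{q_j(x)q_j(y)}\big)^2\le1-\Delta(x,y)^2/4$. Therefore
$$\sum_\omega\mathbb E[I_\omega(x)I_\omega(y)]\le\sum_\omega\sqrt{q_\omega(x)q_\omega(y)}\le e^{-l\Delta(x,y)^2/8}.$$
Integrate over $Y\times Y$ against $\pi\otimes\pi$, and use $\psi_\omega\le I_\omega$. This gives
$$\mathbb E\sum a_\omega^2\le s+e^{-l\kappa^2/8}\le2s.$$

Since $L_n>L$, fewer than $n$ indices satisfy both $a_\omega>0$ and $\beta_\omega\le L^pa_\omega$. Hence
$$\sum a_\omega\le\Big(n\sum a_\omega^2\Big)^{1/2}+L^{-p}\sum\beta_\omega.$$
Take expectations, use (7), and let $\tilde\sigma(t)\to t_+$. For $C_0$ large enough,
$$\pi(Y)\le8\sqrt{2ns}+C\,l^{\alpha p}L^{-p}\le\kappa,$$
as claimed.

Choose a maximal family of points $x_b\in\{F>0\}\setminus Y$ at mutual distances greater than $2\kappa$. Their $\kappa$-balls are disjoint, so there are at most $1/s$ of them. Partition $\{F>0\}\setminus Y$ into measurable sets $Z_b$ on which $\Delta(\cdot,x_b)\le2\kappa$. Since $|a-b|^p\le|a^p-b^p|$ for $a,b\ge0$,
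$$\sum_j\Big\|v_j-\sum_bq_j(x_b)^{1/p}F1_{Z_b}\Big\|^p\le2\kappa+\pi(Y)\le100^{-p}.$$
Let $T$ be the block projection onto the span $W$ of the functions $F1_{Z_b}$. Jensen's inequality and the choice of $\sigma$ give $\sum t_i\operatorname{dist}(u_i,W)\le3/100$. Since $\|u-Tu\|\le2\operatorname{dist}(u,W)$, this proves (5).

**Step 4: one operator of bounded rank.** Consider the vectors $(\|u_i-Tu_i\|)_{i\le r}$, with $T$ ranging over block projections. Their convex hull meets $(-\infty,1/12)^r$. Otherwise a separating hyperplane would give a probability vector $(t_i)$ contradicting (5).

So some finite convex combination $T=\sum_a\theta_aT_a$ of block projections satisfies $\|u_i-Tu_i\|<1/12$ for all $i$. As $\|T\|\le1$, we get $\|u_i-T^3u_i\|<1/4$.

Let $e_{ab}$ be the vectors defining $T_a$, and put $w^p=\sum_{a,b}\theta_ae_{ab}^p$. By Hölder's inequality, the kernel of $T$ is at most $w(x)w(y)^{p-1}$, and it vanishes unless $w(x)w(y)>0$. The map $u\mapsto u/w$ thus identifies $T$ with an integral operator with kernel in $[0,1]$ for the measure $w^pm$. This measure has total mass at most $1/s$, so with respect to it,
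$$\|T\|_{L^p\to L^2}\|T\|_{L^2\to L^p}\le s^{-2},\qquad\|T\|_{\mathrm{HS}}\le s^{-1}.$$
Let $N=\lceil16s^{-6}\rceil$. Replace the middle factor of $T^3$ by its best rank-$N$ approximation on $L^2$. The result is an operator $S$ on $L^p(m)$ with $\|T^3-S\|\le s^{-3}N^{-1/2}\le1/4$. Hence
$$\operatorname{rank}S\le N,\qquad\|S\|\le2,\qquad\|Su_i\|\ge1/2\quad(i\le r).$$

**Step 5: passing to all of $\mathcal U$.** We have such an operator $S_{\mathcal V}$ for each finite $\mathcal V\subset\mathcal U$. Take an ultrafilter containing the tails of this directed family, and set $\mathcal N(u)=\lim_{\mathcal V}\|S_{\mathcal V}u\|$. This is a continuous seminorm, and $\mathcal N\ge1/2$ on $\mathcal U$.

Every $(N+1)$-dimensional subspace contains a unit vector of each $\ker S_{\mathcal V}$. By compactness, it contains a unit vector of $\ker\mathcal N$. So $\ker\mathcal N$ is closed, has codimension at most $N$, and misses $\mathcal U$. Thus $\nu_{N+1}\ge1$, and $N+1\le Bn^6$ for a suitable $B=B(p)$. ∎

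## 4. Decomposition into pieces

For $\phi\in\mathcal A$ with $0\le\phi\le1$, consider the measure $Q_\phi=|D\phi|^p\mu+\phi^pm$, with total mass $Q(\phi)$. Call $\phi$ a *$b$-bump* if
$$Q(\phi)<b\,m(\{\phi=1\}).$$
A $b$-bump has $R(\phi)^p<b$. Put $b_0=2^{p+1}$.

**Lemma 8.** Let $\phi_0$ be a $b$-bump. There are $\phi_0\ge\phi_1\ge\dots\ge0$ in $\mathcal A$ and numbers $\varepsilon_j\to0$ with the following properties. The set $K=\bigcap_j\{\phi_j=1\}$ satisfies $0<m(K)<\infty$. For every $j\geq1$ and $h\in\mathcal A^+$ with $0\le h\le1$,
$$\int h^p\,dQ_{\phi_j}\le b\,m(K\cap\{h>0\})+p^p\int\phi_j^p|Dh|^pd\mu+\varepsilon_j.\tag{8}$$

*Proof.* The functional $\mathcal J(\phi)=Q(\phi)-b\,m(\{\phi=1\})$ is bounded below on $\{\phi\in\mathcal A:0\le\phi\le\phi_0\}$. Choose $\phi_j$ to minimize it within $1/j$ on $\{0\le\phi\le\phi_{j-1}\}$, with $\mathcal J(\phi_j)\le\mathcal J(\phi_{j-1})$. The sets $K_j=\{\phi_j=1\}$ decrease, have finite measure, and satisfy $b\,m(K_j)\ge-\mathcal J(\phi_0)>0$. So $0<m(K)<\infty$.

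The competitor $\psi=\phi_j(1-h^p)$ equals $1$ exactly on $K_j\cap\{h=0\}$. By convexity,
$$|D\psi|^p\le\big((1-h^p)|D\phi_j|+ph^{p-1}\phi_j|Dh|\big)^p\le(1-h^p)|D\phi_j|^p+p^p\phi_j^p|Dh|^p.$$
Also $\psi^p\le(1-h^p)\phi_j^p$. Now $\mathcal J(\phi_j)\le\mathcal J(\psi)+1/j$ gives (8), with $\varepsilon_j=1/j+b\,m(K_j\setminus K)$. ∎

We call such a sequence a *$b$-piece*. It lies *below* any function that dominates $\phi_0$. Put $w=\lim_j\phi_j^p$. The *local structure* $\mathcal S_*$ of the piece has the measures $m|_K$ and $w\mu$, the function space $\mathcal A^+$, and the same gradient. It contains the constants, and it is Hilbertian if $\mathcal S$ is. We write $\|\cdot\|_*$, $\mathcal E_*$ and $R_*$ for its norm, energy and quotient.

**Lemma 9.** Consider a $b$-piece with $b\le2b_0$, and let $f\in\mathcal A^+$.

(a) $\displaystyle\limsup_j\int|f|^pdQ_{\phi_j}\le C\big(\|f\|_*^p+\mathcal E_*(f)\big)$.

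(b) For each $b'>b$ there is $\delta(b,b',p)>0$ with this property: if $R_*(f)<\delta$, then some $b'$-bump $\psi\le\phi_0$ vanishes on $\{f=0\}$.

*Proof.* For (a), apply (8) to $h=f_t$ with $\gamma=2$. Integrate against the finite measure $\rho$, use (4), and let $j\to\infty$.

For (b), choose $\gamma\in(1,2]$ with $\gamma^{p+1}b<b'$. The product rule, the inequality $(x+y)^p\le\gamma x^p+C_\gamma y^p$, and (8) give
$$\limsup_jQ(\phi_jf_t)\le\gamma b\,m(K\cap\{f_t>0\})+C_\gamma'\int w\,\Gamma_t^p\,d\mu.$$
By (4), the $\rho$-integral of the right side is at most $(\gamma b+C'_\gamma c_\gamma\delta^p)\|f\|_*^p$. For small $\delta$ this is strictly less than
$$\gamma^{-p}b'\|f\|_*^p\le\int b'\,m(K\cap\{f_t=1\})\,d\rho.$$
So $\phi_jf_t$ is a $b'$-bump for some $t$ and all large $j$. ∎

In the next statement it is essential that $C_1$ does not depend on $M$.

**Proposition 10.** There is $C_1=C_1(p)$, and for each integer $M\ge1$ there is $\delta_M=\delta_M(p)\in(0,1]$, such that the following holds. Suppose $L_k(\mathcal S)>C_1$, $n\ge2$ and $n^M\ge k$. Then there are local structures $\mathcal S_1,\dots,\mathcal S_r$, possibly with $r=0$, and integers $N_i\ge1$ such that
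$$\sum_iN_i\le k-1,\qquad L_{N_i+1}(\mathcal S_i)\ge1,\qquad L_n(\mathcal S_i)\ge\delta_M.\tag{9}$$
Moreover, every $f\in\mathcal A$ satisfies
$$\sum_i\mathcal E_i(f)\le2\mathcal E(f),\qquad\|f\|^p\le C\Big(\mathcal E(f)+\sum_i\|f\|_i^p\Big).\tag{10}$$

*Proof.* **Step 1: terminal pieces.** Put $b_i=b_0(1+i/M)$. Let $\delta_M$ be the minimum of $1$ and the numbers $\delta(b_i,b_{i+1},p)$ for $0\le i<M$. Call a $b$-piece *terminal* if $b\le2b_0$ and $L_n(\mathcal S_*)\ge\delta_M$.

We claim that there is a terminal piece below every $b_0$-bump $\phi$. Suppose not. Given a $b_i$-bump below $\phi$ with $i<M$, Lemma 8 yields a piece below it, which is not terminal. So there are $n$ disjoint functions with $R_*<\delta_M$. By Lemma 9(b), the $b_i$-bump dominates $n$ disjoint $b_{i+1}$-bumps. After $M$ rounds we have $n^M\ge k$ disjoint $2b_0$-bumps. This contradicts $L_k>C_1$ if $C_1^p\ge2b_0$.

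**Step 2: greedy selection.** Suppose terminal pieces $(\phi_{i,j})_j$, $1\le i\le r$, have been chosen, starting from $r=0$. Put $\Sigma_j=\sum_{i\le r}\phi_{i,j}^p$. Call $u\in\mathcal A$ *free* if it vanishes on $\{\Sigma_j>2^{-p}\}$ for some $j$, and hence for all larger $j$. If a free $b_0$-bump exists, add a terminal piece below it and repeat.

At any finite stage, for all large $j$, the following holds everywhere and for every $i$:
$$\phi_{i,j}>0\quad\Longrightarrow\quad\sum_{i'<i}\phi_{i',j}^p\le2^{-p}.$$
So for large $j$ the sets $\{\phi_{i,j}>1/2\}$ are disjoint. Considering the last $i$ with $\phi_{i,j}>0$ also shows that $\Sigma_j\le2$. This gives the first inequality in (10).

**Step 3: counting.** Suppose $g\in\mathcal A^+$ has $R_i(g)\le1$, and put $u=g\,\zeta(2\phi_{i,j})\in\mathcal A$. Then $u$ vanishes outside $\{\phi_{i,j}>1/2\}$, and
$$\|u\|\ge\|g\|_i,\qquad|Du|\le2\phi_{i,j}|Dg|+4|g||D\phi_{i,j}|.$$
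By Lemma 9(a), $R(u)\le C_1$ for all large $j$, provided $C_1$ is large enough in terms of $p$ alone.

Thus finite disjoint families with $R_i\le1$, one family for each $i$, combine into a single disjoint family in $\mathcal A$ with $R\le C_1$. Their total size is therefore less than $k$.

Let $N_i$ be the largest size of such a family in $\mathcal S_i$. The constant function shows that $N_i\ge1$. Hence (9) holds at every stage, and the selection stops with $r\le k-1$.

**Step 4: the remainder.** Now no free $b_0$-bump exists. If $u$ is free, so is $u_t=\zeta(|u|/t)$, and therefore
$$b_0\,m(\{u_t=1\})\le\mathcal E(u_t)+m(\{u_t>0\}).$$
Integrating with (4) and using $b_0=2^{p+1}$ gives $\|u\|^p\le c_2\mathcal E(u)$.

Given $f\in\mathcal A$ and large $j$, apply this to the free function $u=f\,(1-\zeta(2^{p+1}\Sigma_j))$. By Hölder's inequality and $\Sigma_j\le2$,
$$|f-u|^p\le2^{p+1}\Sigma_j|f|^p,\qquad|Du|\le|Df|+C|f|\Big(\sum_i|D\phi_{i,j}|^p\Big)^{1/p}.$$
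Consequently,
$$\|f\|^p\le C\,\mathcal E(f)+C\sum_i\int|f|^pdQ_{\phi_{i,j}}.$$
Let $j\to\infty$. Lemma 9(a) and the first inequality in (10) give the second. ∎

## 5. Proof of the inequalities in Theorem 1

By Lemma 6, it remains to bound $L_k$. We work either with all gradient structures or with all Hilbertian ones. Each class is closed under scaling and under passing to local structures.

**Claim.** There is $C_2=C_2(p)$ with the following property. Let $n\ge2$, $n^M\ge k$ and $\Theta\ge1$. Suppose that, for every structure $\mathcal S'$ in the class that contains the constants, and every $2\le j\le k$,
$$L_j(\mathcal S')\ge1\ \text{ and }\ L_n(\mathcal S')\ge\delta_M\quad\Longrightarrow\quad\nu_j(\mathcal S')\ge1/\Theta.\tag{11}$$
Then $L_k\le C_2\Theta\,\nu_k$ throughout the class.

To prove this, suppose $L_k(\mathcal S)>C_1$ and apply Proposition 10. By (9) and (11), for each $i$ there are at most $N_i$ continuous linear conditions that force $\|f\|_i^p\le(2\Theta)^p\mathcal E_i(f)$. These conditions are continuous on $L^p(m)$, because $\|f\|_i\le\|f\|$. In total there are at most $k-1$ of them. On their common kernel, (10) gives $\|f\|^p\le C\Theta^p\mathcal E(f)$. So $\nu_k\ge1/(C\Theta)$, and scaling proves the Claim.

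**A finite constant for each $k$.** Take $n=2$ and $M=k$. By Lemma 6, $\nu_j(\mathcal S')\ge\nu_2(\mathcal S')\ge L_2(\mathcal S')/4$. So (11) holds with $\Theta=4/\delta_k$, and
$$L_k\le(4C_2/\delta_k)\,\nu_k.\tag{12}$$

**Induction.** Now fix an integer $M\ge\max\{8,7C_2^2\}$. Given $k$, put $n=\lceil k^{1/M}\rceil$ and $k'=Bn^6$. There is $k_0=k_0(p)\ge2$ such that
$$\ell(k')\le\frac7M\,\ell(k)\qquad\text{for }k\ge k_0.$$
In particular, $k'<k$ for these $k$.

By (12), we can choose $A\ge\max\{1,C_0/\delta_M\}$, depending only on $p$, such that
$$L_k\le A\,\ell(k)^\alpha\nu_k\tag{13}$$
holds throughout the class for all $k<k_0$.

Let $k\ge k_0$, and assume (13) for all smaller indices. We check (11) with $\Theta=A\ell(k')^\alpha$. If $j\le k'$, it follows from the induction hypothesis. If $j>k'$, Proposition 7 gives
$$\nu_j(\mathcal S')\ge\nu_{k'}(\mathcal S')\ge\frac{\delta_M}{C_0\ell(n)^\alpha}\ge\frac1\Theta.$$
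Since $\alpha\ge1/2$, the Claim yields
$$L_k\le C_2(7/M)^\alpha A\,\ell(k)^\alpha\nu_k\le A\,\ell(k)^\alpha\nu_k.$$
This proves (13) for all $k$. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 2.** We use two facts about the slope on $\mathsf W^{1,1}(X,m)$.

- It is positively homogeneous and subadditive [FPSS, Corollary 2.16].
- For continuous $u$ and strictly increasing $\Phi\in C^1(\mathbb R)$, with $\Phi(0)=0$ and $\Phi'$ bounded on an interval containing $0$ and the range of $u$, we have $\Phi(u)\in\mathsf W^{1,1}$ and $|\nabla\Phi(u)|=\Phi'(u)|\nabla u|$ [FPSS, Theorem 2.15].

Let $\mathcal A$ consist of the bounded continuous $u\in\mathsf W^{1,1}(X,m)$ that vanish outside $\overline\Omega$ and have $|\nabla u|\in L^p$. Put $\mu=m$ and $|Du|=|\nabla u|$.

Only countably many level sets of $u$ have positive measure. So symmetry gives $\mathsf P(\{-u>t\};\cdot)=\mathsf P(\{u>-t\};\cdot)$ for a.e. $t$. Hence $-u\in\mathcal A$ with the same slope, and (G1) follows.

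For (G2), write $\Phi=\Phi_+-\Phi_-$ with $\Phi_\pm(0)=0$ and $\Phi_\pm'=(\Phi')_\pm+\varepsilon$. Then $|\nabla\Phi(u)|\le(|\Phi'(u)|+2\varepsilon)|\nabla u|$. Let $\varepsilon\to0$.

By [FPSS, Definition 6.1], each $u\in\mathsf W_0^{1,p}(\Omega,m)$ is an $L^p$ limit, with convergence of energies, of continuous $\mathsf W^{1,1}$ functions supported in $\overline\Omega$. Composing them with $t\mapsto T\arctan(t/T)$, for large $T$, makes them bounded without increasing their slopes. So $\overline{\mathcal E}$ is at most the $p$-energy of [FPSS]. Theorem 1 gives $L_k\le C\log(2k)\lambda_{k,p}(\Omega)^{1/p}$.

Finally, let $u\in\mathcal A$ with $\|u\|>0$, and put $v=\sigma(|u|)^p$ for a ramp $\sigma$. By Hölder's inequality,
$$\operatorname{Var}(v)\le p\|u\|^{p-1}\mathcal E(u)^{1/p},$$
while $\int v\,dm\to\|u\|^p$ as $\sigma(t)\to t_+$. By the coarea formula, some set $\{v>t\}\subset\{u\ne0\}$ has perimeter-to-measure ratio at most $pR(u)+o(1)$. Hence
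$$H_k\le pL_k,\tag{14}$$
which completes the proof. ∎

**Proof of Corollary 3.** In case (a), take $\mathcal A=C_c^1(\Omega)$ and $\mu=m$. This structure is Hilbertian, $\overline{\mathcal E}\le\mathcal F$, and (14) holds by the same argument.

In case (b), replace each pair of points by an interval. Let
$$Z=X\sqcup(X\times X\times[0,1]),$$
with $m$ on the first part and $\mu=J\otimes dt$ on the second. Let $\mathcal A$ consist of the bounded measurable $U$ such that:

- $U|_X$ lies in $L^p(m)$ and vanishes outside $\Omega$;
- each $U(x,y,\cdot)$ is $C^1$, with endpoint values $U(x)$ and $U(y)$;
- $|DU|:=|\partial_tU|$ lies in $L^p(\mu)$.

This is a Hilbertian gradient structure. Truncation and linear interpolation give $\overline{\mathcal E}\le\mathcal F$. Jensen's inequality gives $\mathcal F(U|_X)\le\mathcal E(U)$. Restriction to $X$ preserves disjointness, so Theorem 1 gives (2).

On a graph with edge weights $w_{xy}$ and the degree measure, Hölder's inequality gives
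$$\sum_{\{x,y\}}w_{xy}\big||u(x)|^p-|u(y)|^p\big|\le p\,\mathcal F(u)^{1/p}\|u\|^{p-1}.$$
Together with the coarea formula, this turns (2) into (3). ∎

## 7. Optimality in Theorem 1

Let $k\ge2$. In a probability space, one of any $k$ disjoint sets has measure at most $1/k$.

**Hilbertian structures, $p\ge2$.** Take $\mathbb R^k$ with $m=\mu$ the standard Gaussian measure. Let $\mathcal A$ be the bounded $C^1$ functions with bounded gradient. Linear functions show that $\lambda_{k,p}\le C$. The Gaussian isoperimetric inequality [Le] gives
$$P(E)\ge c\,m(E)\sqrt{\log(1/m(E))}\qquad\text{when }m(E)\le1/2.$$
So $pL_k\ge H_k\ge c\sqrt{\log k}$. The exponent is thus at least $1/2$ for every $p$, even with $\lambda_{k,p}^{1/p}$ in place of $\nu_k$. This also proves that (2) and (3) are optimal for $p\ge2$.

The remaining examples use two facts. Put $d=5^k$.

(i) Every subspace $W\subset\mathbb R^d$ of codimension less than $k$ contains a vector $a$ with $\|a\|_{\ell^1}\le5/2$ and $\|a\|_{\ell^\infty}\ge1/2$. Indeed, by volume packing, two distinct coordinate vectors $e_i,e_j$ are within $1/2$ of each other in the quotient $\ell^1_d/W$. Take $a\in W$ within $1/2$ of $e_i-e_j$.

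(ii) If $f\ge0$ is supported on a set of probability at most $1/k$, then Jensen's inequality gives
$$\operatorname{Ent}f:=\mathbb E[f\log(f/\mathbb Ef)]\ge(\log k)\,\mathbb Ef.$$

**Hilbertian structures, $1\le p\le2$.** Take the structure of Section 6 for the cube $\{\pm1\}^d$, with the uniform probability measure and
$$\mathcal F(u)=\mathbb E\sum_i|u(x)-u(x^{(i)})|^p,$$
where $x^{(i)}$ is $x$ with coordinate $i$ flipped. For $a$ as in (i), the function $u=a\cdot x$ has $\|u\|\ge1/2$ and $\mathcal F(u)^{1/p}\le5$. So $\nu_k\le10$.

Gross's inequality [Gr] states that $\operatorname{Ent}(v^2)\le\frac12\mathbb E\sum_i|v(x)-v(x^{(i)})|^2$. Taking $v=|u|^{p/2}$ and using $p\le2$, we get $\operatorname{Ent}|u|^p\le\frac12\mathcal F(u)$ for every $u$. By (ii), $L_k\ge(2\log k)^{1/p}$.

**General structures, all $p$.** Take $[-1,1]^d$ with $m=\mu$ the uniform probability measure, $\mathcal A=C^1$ and $|Du|=\sum_i|\partial_iu|$. By (i), linear functions again give $\nu_k\le10$.

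For $f\ge0$ on $[-1,1]$,
$$\operatorname{Ent}f\le\max f-\mathbb Ef\le2\,\mathbb E|f'|.$$
Tensorization of entropy [Le] then gives
$$\operatorname{Ent}|u|^p\le2p\,\mathbb E\big[|u|^{p-1}|Du|\big]\le2pR(u)\|u\|^p.$$
By (ii), $L_k\ge(\log k)/(2p)$. This completes the proof of Theorem 1. ∎

## 8. Proof of Theorem 4

The functional $\operatorname{Var}$ is convex and positively homogeneous [FPSS, Lemma 2.6 and Proposition 2.7], and $\operatorname{Var}(\pm\chi_E)=P(E)$. Spans of disjoint indicator functions therefore give $\lambda_{k,1}\le H_k$.

For the other inequality, by rescaling $P$, it suffices to show that $H_k>1$ implies $\lambda_{k,1}\ge1/(36k)$.

For $E\subset\Omega$, let $N(E)\le k-1$ be the largest number of disjoint sets $F\subset E$ with $m(F)>0$ and $P(F)\le m(F)$. The function $N$ is superadditive on disjoint sets. Put $b(n)=\frac13+\frac1{3n}$. Call $E$ *good* if $N(E)\ge1$ and $P(E)<b(N(E))\,m(E)$.

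**Choosing one piece.** Suppose $U\subset\Omega$ has a good subset. Take one, $G_0$, with the least value $n$ of $N$. Put $b=b(n)\le2/3$ and $\mathcal J=P-bm$.

Choose $G_j\subset G_{j-1}$ to minimize $\mathcal J$ within $1/j$ among subsets of $G_{j-1}$, with $\mathcal J(G_j)\le\mathcal J(G_{j-1})$. By lower semicontinuity, $E=\bigcap G_j$ has $\mathcal J(E)<0$ and minimizes $\mathcal J$ among its own subsets. Since $1\le N(E)\le n$, the set $E$ is good. Hence $N(E)=n$.

Let $P(S)<\infty$. Submodularity and symmetry give
$$P(S\setminus E)+P(E\setminus S)\le P(S)+P(E).$$
Minimality gives $P(E)\le P(E\setminus S)+b\,m(E\cap S)$. Therefore
$$P(S\setminus E)\le P(S)+b\,m(E\cap S).\tag{15}$$
Since $E\cap S=S\setminus(S\setminus E)$, it follows that $P(F)\le2P(S)+b\,m(F)$ for $F=E\cap S$. Replacing $S$ by its complement gives the same bound for $F=E\setminus S$.

We claim that
$$\min\{m(E\cap S),\,m(E\setminus S)\}\le6nP(S).\tag{16}$$
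Otherwise both sets satisfy $P(F)<(\frac13+\frac2{3n})m(F)\le m(F)$, so both have $N(F)\ge1$. One of them has $N(F)\le n/2$ and is therefore good. This contradicts the choice of $n$.

**Conclusion.** Starting with $U=\Omega$, repeatedly choose such a piece and remove it from $U$. We obtain disjoint sets $E_1,\dots,E_r$ with $n_i=N(E_i)\ge1$ and $\sum n_i\le k-1$. The process therefore stops. The final set $U$ has no good subset, so $P(F)\ge m(F)/3$ for all $F\subset U$.

For $S\subset\Omega$, iterating (15) gives $P(S\cap U)\le P(S)+\frac23\sum_im(S\cap E_i)$. Thus
$$m(S)\le3P(S)+3\sum_im(S\cap E_i).$$
Let $u\in L^1$ vanish outside $\Omega$ and have finite variation. Apply this bound to $\{u>t\}$ for $t>0$ and to $\{u\le t\}$ for $t<0$, and integrate:
$$\|u\|_1\le3\operatorname{Var}(u)+3\sum_i\int_{E_i}|u|\,dm.$$

Let $c_i$ be a median of $u$ on $E_i$. Integrating (16) over the sets $S=\{u>t\}$ gives $\int_{E_i}|u-c_i|\,dm\le6n_i\operatorname{Var}(u)$. If $\int_{E_i}u\,dm=0$, it follows that $\int_{E_i}|u|\,dm\le12n_i\operatorname{Var}(u)$.

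Every set of genus at least $k$ contains a function satisfying these $r\le k-1$ linear conditions. For that function,
$$\|u\|_1\le\big(3+36(k-1)\big)\operatorname{Var}(u)\le36k\operatorname{Var}(u).$$

**Optimality.** On $X=\Omega=[0,1]$ with Lebesgue measure, put $P(E)=1$ if $0<m(E)<1$, and $P(E)=0$ otherwise. All the hypotheses hold, and $H_k=k$ for $k\ge2$. The map
$$a\mapsto\operatorname{sign}(a_1+a_2x+\dots+a_kx^{k-1})$$
is odd and continuous from $S^{k-1}$ to the unit sphere of $L^1$. Its values have variation at most $2$. By the Borsuk–Ulam theorem, $\lambda_{k,1}\le2$. ∎
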